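# SELF-INTERSECTION LOCAL TIME: EXACT TAIL ASYMPTOTICS, THE CRITICAL MOMENT, AND AN INTEGRAL TEST

Claude

*Autonomous unpublished manuscript*

Let $\beta_t$ be the renormalized self-intersection local time of planar Brownian motion and let $\gamma$ be its critical exponent. We prove that $\mathbb P(\beta_1\ge t)\sim Ct^{1/2-\gamma/2\pi}e^{-\gamma t}$ and identify $C$. In particular, $\mathbb Ee^{\gamma\beta_1}=\infty$. We also find the exact tail of the density of states of the two-dimensional Anderson Hamiltonian with white noise potential, and an integral test for $\beta_t$ as $t\to\infty$.

**1. Introduction.** Let $X$ be a planar Brownian motion with heat kernel $p_t$, and let

$$\beta_t=\lim_{\varepsilon\to0}\Big[\int_0^t\!\!\int_0^sp_\varepsilon(X_s-X_u)\,du\,ds-\mathbb E\int_0^t\!\!\int_0^sp_\varepsilon(X_s-X_u)\,du\,ds\Big].\tag{1.1}$$

Le Gall [13] showed that the exponential moments of $\beta_1$ have a finite positive critical exponent $\gamma$. Bass and Chen [2] proved that

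$$\lim_{t\to\infty}t^{-1}\log\mathbb P(\beta_1\ge t)=-\gamma=-A^{-4},\tag{1.2}$$

where $A$ is the best constant in

$$\|f\|_4\le A\|\nabla f\|_2^{1/2}\|f\|_2^{1/2},\qquad f\in H^1(\mathbb R^2).\tag{1.3}$$

This paper sharpens their work in three ways.

1. We determine $\mathbb P(\beta_1\ge t)$ up to a factor $1+o(1)$. This settles the behavior of the exponential moments at the critical exponent.
2. We do the same for the Brownian bridge and for the density of states of white noise.
3. We replace their lim sup law of the iterated logarithm by an integral test.

The limit (1.2) has been extended to stable processes [3] and to random walks [4]; see also [8]. Matsuda [14] obtained the corresponding logarithmic asymptotics for the integrated density of states. Recently Park [16] identified the limiting occupation measure given large mutual intersections, or large self-intersections in dimension one. These results are on the logarithmic scale. To our knowledge, even the finiteness of $\mathbb Ee^{\gamma\beta_1}$ was undecided.

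Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$. The Hilbert–Schmidt operator $K=Q(1-\Delta)^{-1}Q$ has eigenvalues

$$1=\kappa_0>\kappa_1=\kappa_2=\tfrac13>\kappa_3\ge\kappa_4\ge\cdots>0.$$

Write $\gamma_{\rm E}$ for Euler's constant, and set

$$\nu=\frac{\gamma}{2\pi},\qquad D=\prod_{j\ge3}e^{-\kappa_j}\Big(\frac{1-\kappa_j}{1-3\kappa_j}\Big)^{1/2}.$$

The product converges because $\sum\kappa_j^2<\infty$.

THEOREM 1.1. *As $t\to\infty$,*

$$\mathbb P(\beta_1\ge t)\sim C_\beta\,(\gamma t)^{1/2-\nu}e^{-\gamma t},\qquad C_\beta=\frac{\|Q\|_1^2\,\|Q\nabla Q\|_2^2}{2\pi^{3/2}\|Q\|_2^4}\,e^{\nu(1-\gamma_{\rm E})-5/3}\,D.$$

Testing (1.3) on a Gaussian gives $\nu\le1$. Numerically $\nu\approx0.9311$ [18], so the power of $t$ is about $-0.4311$. Integrating the tail gives the following.

COROLLARY 1.2. *We have $\mathbb Ee^{\gamma\beta_1}=\infty$ and, as $\theta\uparrow\gamma$,*

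$$\mathbb Ee^{\theta\beta_1}\sim C_\beta\,\Gamma(\tfrac32-\nu)\,(1-\theta/\gamma)^{\nu-3/2}.$$

Let $\beta_1^\circ$ be defined by (1.1) for the Brownian bridge from $0$ to $0$ of duration one. Let $\xi$ be white noise on $\mathbb R^2$, and let $\mathcal N$ be the integrated density of states, constructed in [14], of the limit of the operators $-\frac12\Delta-p_{\varepsilon/2}*\xi+\frac1{2\pi}\log\frac1\varepsilon$.

THEOREM 1.3. *Let $C^\circ=4\pi e^{-\nu}\|Q\|_2^2\|Q\|_1^{-2}C_\beta$. Then $\mathcal N$ has a monotone density $\mathcal N'$ and, as $t\to\infty$,*

$$\mathbb P(\beta^\circ_1\ge t)\sim C^\circ(\gamma t)^{3/2-\nu}e^{-\gamma t},\qquad \mathcal N'(-t)\sim\frac{\gamma^\nu}{2\pi}C^\circ(\gamma t)^{3/2-\nu}e^{-\gamma t}.$$

Asymptotics of this form for the density of states were predicted by Brézin and Parisi [6], by a nonrigorous instanton calculation.

THEOREM 1.4. *Let $g$ be positive and nondecreasing on $[1,\infty)$. Almost surely, $\limsup_{t\to\infty}(\gamma\beta_t/t-g(t))$ equals $-\infty$ or $+\infty$ according as*

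$$\int_1^\infty g(t)^{3/2-\nu}e^{-g(t)}\,\frac{dt}t$$

*converges or diverges. In particular,*

$$\limsup_{t\to\infty}\frac{\gamma\beta_t/t-\log\log t}{\log\log\log t}=\frac52-\nu\qquad a.s.$$

Section 2 introduces a change of measure, and Sections 3 and 4 contain estimates under the new measure. Theorems 1.1, 1.3 and 1.4 are proved in Sections 5, 6 and 7.

Combining a change of measure with a local limit theorem goes back to Bahadur and Ranga Rao [1]. Laplace approximations for smooth functionals of uniformly ergodic processes are given in [5, 11]. We also use the dyadic decomposition of [17, 13], the compactification of [15], and a version of the collective coordinates used in [6]. The main difficulty is that our functional is singular and is taken at its critical exponent. The key step, Proposition 3.3, shows that after finitely many modes are removed, the remainder has an arbitrarily large exponential decay rate in the range that matters.

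**2. Preliminaries.** The letters $c,C$ denote positive constants that may change from line to line. We write $\|\cdot\|$ for operator norms between $L^2$ spaces and $\mathbb P^x$ for the law of $X$ started at $x$. For a time set $I$, put $\ell_I(f)=\int_If(X_s)\,ds$ and $\ell_t=\ell_{[0,t]}$.

Let $\alpha_\varepsilon(I,J)=\int_I\int_Jp_\varepsilon(X_s-X_u)\,du\,ds$. For intervals $I,J$ with disjoint interiors, the limits

$$\alpha(I,J)=\lim_{\varepsilon\to0}\alpha_\varepsilon(I,J),\qquad B(I)=\lim_{\varepsilon\to0}\Big[\tfrac12\alpha_\varepsilon(I,I)-\frac{|I|}{2\pi}\log\frac1\varepsilon\Big]$$

exist in every $L^p(\mathbb P)$; see [8], Chapter 2. Write $B_t=B([0,t])$. For adjacent $I,J$,

$$B(I\cup J)=B(I)+B(J)+\alpha(I,J),\qquad B_t=\beta_t+\frac t{2\pi}(\log t-1).\tag{2.1}$$

The process $\beta_t$ is continuous, $\beta_t$ has the law of $t\beta_1$, and $\mathbb Ee^{c|\beta_1|}<\infty$ for some $c$ [13].

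We use the following facts about $Q$ [18, 19, 12, 7].

- It is unique and smooth, and it decays exponentially together with its derivatives.
- We have $\|Q\|_2^2=\|\nabla Q\|_2^2=\frac12\|Q\|_4^4=2\gamma$. The nonnegative extremals of (1.3) are the functions $aQ(b(\cdot-x))$.
- The operator $L_-=1-\Delta-Q^2$ is nonnegative, with kernel spanned by $Q$.
- The operator $L_+=1-\Delta-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q,\partial_2Q$.

By the Birman–Schwinger principle, the last two facts give the ordering of the $\kappa_j$ stated above. Set

$$\phi=Q/\|Q\|_2,\qquad\rho=\phi^2,\qquad V=\gamma\rho,\qquad H=\tfrac12(1-\Delta)-V=\tfrac12L_-.$$

Then $\int V\rho=1$. Choose an orthonormal eigenbasis $(e_j)$ of $K$ with $e_0=\sqrt\gamma\rho$ and $e_i=\partial_i\rho/\|\partial_1\rho\|_2$ for $i=1,2$. Since $e_j\in Q\cdot H^2$, each $e_j$ is bounded, uniformly continuous and integrable.

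Let $P_0$ be the projection onto $\phi$ and $P_1=1-P_0$. Let $h_t$ be the kernel of $e^{-tH}$ and $\bar h_t=h_t-\phi\otimes\phi$. Since $V$ is bounded and $H$ has a spectral gap,

$$\|e^{-tH}P_1\|\le e^{-ct},\qquad\sup_y\|\bar h_t(\cdot,y)\|_2\le Ct^{-1/2}e^{-ct}.\tag{2.2}$$

For a functional $F$ of the path on $[0,t]$, define

$$\mathcal T_t[F]f(x)=\mathbb E^x\big[e^{\ell_t(V)-t/2}Ff(X_t)\big],\qquad\widehat{\mathbb E}F=\langle\phi,\mathcal T_t[F]\phi\rangle.$$

Under $\widehat{\mathbb P}$, the process $X$ is stationary and Markov, with marginal density $\rho$. Write $[F]_m=(\widehat{\mathbb E}|F|^m)^{1/m}$. By the Cauchy–Schwarz inequality,

$$\|\mathcal T_t[F]\|\le e^{Ct}\sup_x(\mathbb E^xF^2)^{1/2}.\tag{2.3}$$

Call $f$ *centered* if it is bounded and $\int f\rho=0$. For such $f$ put

$$\sigma^2(f)=2\gamma\langle f\phi,H^{-1}f\phi\rangle=2\langle Qf,L_-^{-1}Qf\rangle.$$

If $\|f\|_\infty$ is small, analytic perturbation theory shows that the top of the spectrum of $f-H$ is a simple eigenvalue

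$$\Lambda(f)=\sigma^2(f)/2\gamma+O(\|f\|_\infty^3).\tag{2.4}$$

It is uniformly separated from the rest of the spectrum, and its eigenfunction is $\phi+O(\|f\|_\infty)$ in $L^2$. Chebyshev's inequality then gives

$$\widehat{\mathbb P}(|\ell_t(V)-t|\ge\delta t)\le2e^{-c(\delta)t}.\tag{2.5}$$

The functions $f_0=e_0-\gamma^{-1/2}$ and $f_j=e_j$, $j\ge1$, are centered and linearly independent. Put $b_j=\gamma^{-1/2}\int e_j$, so that $b_0=1$ and $b_1=b_2=0$. For $j\ge1$ put $\sigma_j^2=2\kappa_j/(1-\kappa_j)$. Thus $\sigma_1^2=\sigma_2^2=1>\sigma_3^2$.

LEMMA 2.1. *Let $G_j$, $j\ge1$, be independent $N(0,\sigma_j^2)$ variables and let $G_0=-\sum_{j\ge3}b_jG_j$. Then $\operatorname{Var}\sum\lambda_jG_j=\sigma^2(\sum\lambda_jf_j)$ for all finite sums. Moreover,*

$$\sum_{j\ge3}\frac{b_j^2\sigma_j^2}{1-\sigma_j^2}=1.\tag{2.6}$$

PROOF. Let $u_j=(1-\Delta)^{-1}(Qe_j)$. Then

$$Qu_j=\kappa_je_j,\qquad L_-u_j=(1-\kappa_j)Qe_j,\qquad L_+u_j=(1-3\kappa_j)Qe_j.$$

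Hence $2\langle Qf,L_-^{-1}Qe_j\rangle=\sigma_j^2\int fe_j$ for centered $f$ and $j\ge1$. This identifies every covariance except $\operatorname{Var}G_0$.

The $u_j$ form an orthogonal basis of $H^1$ with squared norms $\kappa_j$. Expanding $w\in H^1$ in this basis gives

$$\langle w,Q\rangle=\sqrt\gamma\sum_{j\ge0}b_j\langle w,Qe_j\rangle.$$

The choice $w=L_-^{-1}(Qf_0)$ gives $\sigma^2(f_0)=\sum_{j\ge1}b_j^2\sigma_j^2$.

Next take $w=Q+x\cdot\nabla Q$, which satisfies $L_+w=-2Q$ and $\langle w,Q\rangle=0$. Pairing $L_+w$ with $u_j$ gives $(1-3\kappa_j)\langle w,Qe_j\rangle=-2\sqrt\gamma\,\kappa_jb_j$. Therefore $\sum_{j\ne1,2}2\kappa_jb_j^2/(1-3\kappa_j)=0$. The term $j=0$ equals $-1$, and (2.6) follows. □

In particular $(G_0,\dots,G_{N-1})$ is nondegenerate. We denote its density by $\mathfrak n_N$.

**3. Moment estimates.** For $N\ge1$ define

$$U_N(I)=B(I)-\tfrac12\sum_{j=0}^{N-1}\ell_I(e_j)^2,\qquad W_N(I,J)=\alpha(I,J)-\sum_{j=0}^{N-1}\ell_I(e_j)\ell_J(e_j).$$

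For adjacent intervals, $U_N(I\cup J)=U_N(I)+U_N(J)+W_N(I,J)$. In this section constants do not depend on $N$ unless indicated.

LEMMA 3.1. *There are numbers $\delta_N\to0$ such that, for $t\ge1$, $m\ge1$ and $W=W_N([0,t],[t,2t])$,*

$$\|\mathcal T_{2t}[W^m]\|^{1/m}\le Cm(\delta_Nt+m\wedge t).$$

PROOF. Let $\Pi$ be the projection onto the closed span of $\{e_j:j\ge N\}$. Then $\langle\Pi(p_\varepsilon*\ell_{[0,t]}),\Pi(p_\varepsilon*\ell_{[t,2t]})\rangle\to W$ in every $L^p(\mathbb P^x)$, uniformly in $x$. For $f\in L^2$ put

$$\Phi_f(x,y_1,\dots,y_m)=\int_{s_1+\dots+s_{m+1}=t}h_{s_1}(x,y_1)\cdots h_{s_m}(y_{m-1},y_m)\,(e^{-s_{m+1}H}f)(y_m)\,ds.$$

The function $\mathcal T_t[(p_\varepsilon*\ell_t)^{\otimes m}]f$ is obtained from $\Phi_f$ by convolving with $p_\varepsilon$ in each $y_i$ and summing over the $m!$ permutations of the $y_i$. Use the Markov property at time $t$, reverse the first half of the path, and let $\varepsilon\to0$ by means of (2.3). We obtain

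$$|\langle f,\mathcal T_{2t}[W^m]f'\rangle|\le(m!)^2\,\|\Pi^{\otimes m}\Phi_f\|_2\,\|\Pi^{\otimes m}\Phi_{f'}\|_2,\tag{3.1}$$

where $\Pi^{\otimes m}$ acts on the $y$ variables.

Let $\|f\|_2=1$ and $M_sf(x,y)=h_s(x,y)f(y)$. The integrand of $\Phi_f$ is $M_{s_1}\cdots M_{s_m}e^{-s_{m+1}H}f$, with each operator acting on the first variable. By (2.2), $\|M_s\|\le C(1+s^{-1/2})$. So for $z\ge1$,

$$\|\Phi_f\|_2\le e^{zt}\Big(\int_0^\infty e^{-zs}\|M_s\|\,ds\Big)^m\le e^{zt}(Cz^{-1/2})^m.$$

Taking $z=m/t$ proves the lemma when $m\ge t$.

For $m<t$, let $a_{ik}(s)=\|(P_i\otimes\Pi)M_sP_k\|$. We have $(P_0\otimes\Pi)M_sf=\phi\otimes\Pi(\phi f)$ and $\Pi\rho=0$. Hence

$$a_{00}=0,\qquad a_{01}\le C,\qquad a_{10}(s)+a_{11}(s)\le Cs^{-1/2}e^{-cs}.$$

Also $a_{10}(s)$ is the norm of $1\otimes\Pi$ applied to the fixed $L^2$ function $\bar h_s(x,y)\phi(y)$. By dominated convergence, $\delta_N:=\int_0^\infty a_{10}(s)\,ds\to0$.

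Insert $1=P_0+P_1$ before each of the $m+1$ operators. This bounds $\|\Pi^{\otimes m}\Phi_f\|_2$ by the sum, over $(i_0,\dots,i_m)\in\{0,1\}^{m+1}$, of the convolutions

$$(a_{i_0i_1}*\cdots*a_{i_{m-1}i_m}*a_{i_m})(t),\qquad a_0(s)=1,\quad a_1(s)=e^{-cs}.$$

The sequence with no zeros contributes at most $C^m$. Consider a sequence with $l+1$ zeros. It contributes nothing unless no two zeros are adjacent, and then $l\le m/2$. The $l+1$ factors whose first index is $0$ are bounded. The other factors are integrable, and at least $l$ of them equal $a_{10}$. The contribution is therefore at most

$$C^m(\delta_Nt)^l/l!\le(Ce)^m(1+\delta_Nt/m)^{m/2}.$$

Substituting in (3.1) completes the proof. □

LEMMA 3.2. *Let $t\ge1$ and suppose $\|\mathcal T_t[F^m]\|\le m!\,a^m$ for all $m\ge1$. Let $F_i$ be $F$ evaluated on the path over $[(i-1)t,it]$. Then*

$$\Big[\sum_{i=1}^n(F_i-\widehat{\mathbb E}F)\Big]_m\le Cam\sqrt n.$$

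PROOF. For $|\lambda|\le c/a$, the operator $\mathcal A=\mathcal T_t[e^{\lambda F}]$ is within $2|\lambda|a$ of $e^{-tH}$. Thus its off-diagonal blocks with respect to $P_0,P_1$ have norm at most $2|\lambda|a$, and $\|P_1\mathcal AP_1\|\le1-c$. Also $\|P_0\mathcal AP_0\|=1+\lambda\widehat{\mathbb E}F+O(\lambda^2a^2)$. Comparison with the $2\times2$ matrix of these bounds gives $\|\mathcal A\|\le1+\lambda\widehat{\mathbb E}F+C\lambda^2a^2$.

Since $\widehat{\mathbb E}e^{\lambda\sum F_i}=\langle\phi,\mathcal A^n\phi\rangle$, we obtain $\widehat{\mathbb E}e^{\lambda\sum(F_i-\widehat{\mathbb E}F)}\le e^{Cn\lambda^2a^2}$. Take $\lambda=\pm c/(a\sqrt n)$. □

Let $\bar U_N(t)=U_N([0,t])-\widehat{\mathbb E}U_N([0,t])$.

PROPOSITION 3.3. (a) *For $t\ge1$ and $m\ge1$, we have $[\bar U_N(t)]_m\le C_Nmt$.*

(b) *For each $\varepsilon>0$ there are $a>0$ and $N_0$ such that, for $N\ge N_0$, $t\ge t_0(N,\varepsilon)$ and $u>0$,*

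$$\widehat{\mathbb P}(|\bar U_N(t)|\ge ut)\le e^2(e^{-u/\varepsilon}+e^{-at}).$$

PROOF. Bisect $[0,t]$ repeatedly until the pieces have length in $[1,2)$. Then $U_N([0,t])$ is the sum of $U_N$ over the final pieces, plus $2^k$ terms $W_N$ from the $k$th generation of bisections, $k=0,1,\dots$.

Let $m$ be even. By (2.3), the exponential integrability of $\beta_1$ and Lemma 3.2, the centered sum over the final pieces has norm at most $C_Nm\sqrt t$. By Lemmas 3.1 and 3.2, the centered sum from generation $k$ has norm at most $Cmt2^{-k/2}$. By Lemma 3.1 and the triangle inequality, its norm is also at most $Cmt(\delta_N+2^km/t)$. Hence

$$\frac{[\bar U_N(t)]_m}{mt}\le\frac{C_N}{\sqrt t}+C\sum_{k\ge0}\min\Big(2^{-k/2},\ \delta_N+\frac{2^km}t\Big).$$

This proves (a). The right-hand side is at most $\varepsilon/e$ if $m\le at$ with $a$ small, $N$ is large, and then $t$ is large. For (b), apply Chebyshev's inequality with $m$ the largest even integer not exceeding $\min(u/\varepsilon,at)$. □

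PROPOSITION 3.4. *The quantity $\gamma t^{-1}\widehat{\mathbb E}U_N([0,t])$ is bounded on $t\ge1$. As $t\to\infty$ it converges to*

$$\mu_N=\nu(\log2-\gamma_{\rm E})-\sum_{j<N}\kappa_j+\sum_{j\ge N}\frac{\kappa_j^2}{1-\kappa_j}.$$

PROOF. Let $\Gamma_s=\phi e^{-sH}\phi$ and $\Gamma_s^0=\phi e^{-s(1-\Delta)/2}\phi$. These are positive trace class operators with continuous kernels. The kernel of $\Gamma_s$ is the joint density of $(X_0,X_s)$ under $\widehat{\mathbb P}$.

For $s\le t$, the Feynman–Kac formula gives $|\Gamma_s-\Gamma_s^0|(x,y)\le C_t\phi(x)\phi(y)$. So $\iint(\Gamma_s-\Gamma^0_s)(x,y)p_\varepsilon(x-y)\,dx\,dy$ converges boundedly to $\operatorname{Tr}(\Gamma_s-\Gamma^0_s)$. Since $\phi*\phi(z)=1+O(|z|^2)$,

$$\iint\Gamma_s^0(x,y)p_\varepsilon(x-y)\,dx\,dy=\frac{e^{-s/2}(1+O(\varepsilon))}{2\pi(s+\varepsilon)}.$$

Also $\int_0^\infty e^{-s/2}(s+\varepsilon)^{-1}ds=\log(2/\varepsilon)-\gamma_{\rm E}+o(1)$. It follows that

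$$\widehat{\mathbb E}U_N([0,t])=\frac{t(\log2-\gamma_{\rm E})}{2\pi}+O(1)+\int_0^t(t-s)\Big[\sum_{j\ge N}\langle e_j,(\Gamma_s-\Gamma_s^0)e_j\rangle-\sum_{j<N}\langle e_j,\Gamma_s^0e_j\rangle\Big]ds.$$

The sum of the absolute values of the terms in brackets is integrable on $(0,\infty)$. For $s\ge1$ it is at most $Ce^{-cs}$ by (2.2), because $\phi e_j\perp\phi$ for $j\ge1$. For $s\le1$, Duhamel's formula and Hilbert–Schmidt norms bound the trace norm of $\Gamma_s-\Gamma_s^0$ by $C\int_0^s(u(s-u))^{-1/2}du=C\pi$.

We may therefore divide by $t$, let $t\to\infty$, and integrate term by term. It remains to note that $\gamma\int_0^\infty\Gamma_s^0\,ds=K$, and that $\gamma\int_0^\infty\langle e_j,\Gamma_se_j\rangle\,ds=\sigma_j^2/2=\kappa_j/(1-\kappa_j)$ for $j\ge1$. □

**4. Local limit estimates.** From now on $T$ is large. Put

$$S=\ell_T(V)-T,\qquad Z_j=\sqrt{\gamma/T}\,\ell_T(f_j),\qquad R_N=\gamma U_N([0,T])/T.$$

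Note that $Z_0=S/\sqrt T$. Let $\chi$ be the indicator of $\{|x|\le T^2\}$. Define a finite Markov measure on paths by

$$\mathbb M[F]=\langle\chi,\mathcal T_T[F]\chi\rangle=e^{T/2}\int\mathbb E^x[\chi(X_0)\chi(X_T)e^SF]\,dx.\tag{4.1}$$

LEMMA 4.1. (a) *If $0\le F\le1$, then $\mathbb M[F]\le C(\widehat{\mathbb E}F)^{1/5}+Ce^{-cT}$.*

(b) *If $f$ is centered, $\|f\|_\infty\le c$, and $J$ is a possibly empty interval, then*

$$\mathbb M[\exp\ell_{[0,T]\setminus J}(f)]\le C\exp\big(T\sigma^2(f)/2\gamma+CT\|f\|_\infty^3+CT^{1/4}\|f\|_\infty\big).$$

(c) *The image of $\mathbb M$ under $(Z_0,\dots,Z_{N-1})$ converges weakly to $\|\phi\|_1^2\,\mathfrak n_N$.*

PROOF. The density of $\mathbb M$ with respect to $\widehat{\mathbb P}$ is at most $1/(\phi(X_0)\phi(X_T))$. By (2.2),

$$\mathbb M(\phi(X_T)<\lambda)=\mathbb M(\phi(X_0)<\lambda)\le\|\phi\|_1\int_{\{\phi<\lambda\}}\phi+\pi T^4e^{-cT}.$$

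Thus $\mathbb M[F]\le\lambda^{-2}\widehat{\mathbb E}F+C\lambda^{1/2}+Ce^{-cT}$. Optimizing in $\lambda$ gives (a).

For (b), delete the first and last $\tau=T^{1/4}$ units of time from the exponent. This changes it by at most $2\tau\|f\|_\infty$. What remains is $\langle e^{-\tau H}\chi,\mathcal Ae^{-\tau H}\chi\rangle$, where $\mathcal A$ is a product of semigroups generated by $-H$ and $f-H$. Now $e^{-\tau H}\chi\to\|\phi\|_1\phi$ in $L^2$, and $\|\mathcal A\|\le\max(1,e^{T\Lambda(f)})$. So (b) follows from (2.4).

For $f=\sqrt{\gamma/T}\sum\lambda_jf_j$ and $J=\varnothing$, the same computation gives the limit $\|\phi\|_1^2\exp(\frac12\sigma^2(\sum\lambda_jf_j))$. Lemma 2.1 now yields (c). □

For $\theta\in\mathbb R^N$, let $f_\theta=\sum_{j<N}\theta_jf_j$ and let $h_t^\theta$ be the kernel of $e^{-t(H-if_\theta)}$. For $J=[s_1,s_2]\subset[0,T]$ put

$$r_\theta=|h^\theta_{|J|}(X_{s_1},X_{s_2})|\big/h_{|J|}(X_{s_1},X_{s_2})\le1.$$

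This is the modulus of the conditional expectation of $e^{i\ell_J(f_\theta)}$ given the path outside $(s_1,s_2)$.

LEMMA 4.2. *Fix $N$, $\Theta$ and $n\ge2$. If $|J|=T/n$ and $|\theta|\le\Theta$, then $\mathbb M[r_\theta]\le Ce^{-c|\theta|^2T}$.*

PROOF. Let $\mathcal K$ be the symmetric operator with kernel $|h_1^\theta|$. Then $\widehat{\mathbb E}r_\theta\le\|\mathcal K\|^{\lfloor T/n\rfloor}$. By Lemma 4.1(a), it suffices to show that $\|\mathcal K\|\le1-c|\theta|^2$.

The kernel of $\mathcal G=e^{-H}-\mathcal K$ lies between $0$ and $C|\theta|^2h_1$. Let $Y=(\ell_1(f_j))_{j<N}$, and let $Y'$ be a conditionally independent copy given $(X_0,X_1)$. Then

$$\langle\phi,\mathcal G\phi\rangle\ge\tfrac12\widehat{\mathbb E}[1-\cos\theta\cdot(Y-Y')]\ge c\,\widehat{\mathbb E}\big[(\theta\cdot(Y-Y'))^2;\,|Y-Y'|<1/\Theta\big].$$

The last quadratic form is positive definite. Indeed, the conditional law has full support in the connected space of paths with given endpoints. For $\theta\ne0$, the continuous functional $\theta\cdot Y$ is not constant on that space, and hence not locally constant. Thus $\langle\phi,\mathcal G\phi\rangle\ge c|\theta|^2$.

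If $f\ge0$ and $\|f\|_2=1$, then

$$\langle f,\mathcal Kf\rangle\le1-c\|P_1f\|_2^2-\langle f,\mathcal Gf\rangle,\qquad\langle f,\mathcal Gf\rangle\ge(c-C\|P_1f\|_2)^+|\theta|^2.$$

Whether or not $\|P_1f\|_2$ is small, this gives $\langle f,\mathcal Kf\rangle\le1-c|\theta|^2$. □

Say that an event *omits* an interval if it is determined by the path outside the interior of that interval. Define

$$\mathbb M^*(E)=\sqrt T\,\sup_u\mathbb M(E\cap\{|S-u|\le1\}).$$

PROPOSITION 4.3. (a) *If $E$ omits an interval of length $T/n$ and $0<q<1$, then $\mathbb M^*(E)\le C_{n,q}\mathbb M(E)^q$.*

(b) *Let $F(s,z)$ be bounded and almost everywhere continuous on $\mathbb R\times\mathbb R^{N-1}$, and zero for large $|s|$. Then*

$$\sqrt T\,\mathbb M[F(S,Z_1,\dots,Z_{N-1})]\to\|\phi\|_1^2\iint F(s,z)\,\mathfrak n_N(0,z)\,ds\,dz.$$

PROOF. Given a compact interval, choose a Fejér kernel $\psi\ge0$ that is positive on it. Its Fourier transform $\hat\psi$ is continuous and compactly supported.

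For (a), use the Markov property, Hölder's inequality and Lemma 4.2 with $N=1$. For $\theta$ in the support of $\hat\psi$,

$$|\mathbb M[1_Ee^{i\theta S}]|\le\mathbb M[1_Er_{\sqrt\gamma\theta}]\le C\mathbb M(E)^qe^{-c\theta^2T}.$$

Fourier inversion gives $\mathbb M[1_E\psi(S-u)]\le CT^{-1/2}\mathbb M(E)^q$.

For (b), write $Z=(Z_1,\dots,Z_{N-1})$. Then

$$\sqrt T\,\mathbb M[\psi(S)e^{i\omega S+i\lambda\cdot Z}]=\frac1{2\pi}\int\hat\psi(\theta/\sqrt T-\omega)\,\mathbb M[e^{i\theta Z_0+i\lambda\cdot Z}]\,d\theta.$$

By Lemma 4.2 the integrand is dominated by $Ce^{-c\theta^2}$. By Lemma 4.1(c), the right-hand side tends to $\|\phi\|_1^2\hat\psi(-\omega)\int e^{i\lambda\cdot z}\mathfrak n_N(0,z)\,dz$. Lévy's continuity theorem gives weak convergence of the images under $(S,Z)$ of the measures $\sqrt T\psi(S)\mathbb M$. Apply this to $F/\psi$. □

Fix $\eta\in(0,1)$ with $(1+\eta)^6\sigma_3^2\le1$.

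PROPOSITION 4.4. (a) *For each $\varepsilon>0$ there are $a>0$ and $N_0$ such that, for $N\ge N_0$, all sufficiently large $T$ and all $u>0$,*

$$\mathbb M^*(|R_N-\mu_N|\ge u)\le C(e^{-u/\varepsilon}+e^{-aT}).$$

*Here $C$ does not depend on $\varepsilon$ or $N$.*

(b) *There is $a>0$ such that $\mathbb M^*(R_3\ge u)\le C(e^{-(1+\eta)u}+e^{-aT})$ for all $u$.*

PROOF. Let $I_1,I_2,I_3$ be the thirds of $[0,T]$. Then

$$U_N([0,T])=U_N(I_1\cup I_2)+U_N(I_2\cup I_3)-U_N(I_2)+W_N(I_1,I_3).$$

Center each term under $\widehat{\mathbb P}$. Proposition 3.3(b) applies to the left-hand side and to the first three terms on the right, and so also controls the fourth. Each term on the right omits one of the thirds. Part (a) follows from Lemma 4.1(a), Proposition 4.3(a) and Proposition 3.4, after renaming $\varepsilon$ and $a$.

For (b), let $p=1+\eta$ and write $R_3=R_N+\frac12|Z'|^2$, where $Z'=(Z_3,\dots,Z_{N-1})$. By (a), we can fix $N$ so that the event $\{R_N\ge(1-1/p)u\}$ satisfies the desired bound. It remains to treat $\{\frac12|Z'|^2\ge u/p\}$. By monotonicity we may assume $0<u\le aT$ with $a$ small.

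Divide $[0,T]$ into $n$ equal intervals, where $(1-1/n)^2\ge1/p$. Let $Z^{(l)}$ be $Z'$ with the $l$th interval removed from the time integrals. Since $(n-1)Z'=\sum_lZ^{(l)}$, some $l$ satisfies $\frac12|Z^{(l)}|^2\ge u/p^2$. Hence $\lambda\cdot Z^{(l)}\ge w:=(2u/p^3)^{1/2}$ for some $\lambda$ in a fixed finite set of unit vectors.

Apply Lemma 4.1(b) to $f=w\sigma_3^{-2}\sqrt{\gamma/T}\sum\lambda_je_j$. For $a$ small,

$$\mathbb M(\lambda\cdot Z^{(l)}\ge w)\le C\exp\Big(-\frac{w^2}{2\sigma_3^2}+\frac{Cw^3}{\sqrt T}+\frac{Cw}{T^{1/4}}\Big)\le C\exp\Big(-\frac{w^2}{2p\sigma_3^2}\Big)\le Ce^{-p^2u}.$$

This event omits the $l$th interval, so Proposition 4.3(a) with $q=1/p$ completes the proof. □

**5. The upper tail.** Let $\mathcal E_T=\{B_T\ge T^2/2\gamma\}$. Since $\sqrt\gamma e_0=V$, for every $N\ge1$ we have

$$\mathcal E_T=\Big\{S+\tfrac12\sum_{j=0}^{N-1}Z_j^2+R_N\ge0\Big\}.\tag{5.1}$$

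Let $L_T=\ell_T/T$ and let $d$ be the bounded Lipschitz metric. Let $\Omega_\delta$ be the event that some translate of $L_T$ is at distance less than $\delta$ from $\rho$. We first prove a counterpart, for $B_T$, of the concentration results in [16].

PROPOSITION 5.1. *For each $\delta>0$ there is $c>0$ such that $\mathbb P(\mathcal E_T\setminus\Omega_\delta)\le e^{-(1/2+c)T}$ for large $T$.*

PROOF. *Step 1.* We show that, given $a,M>0$, for all small $\varepsilon$ and then all large $T$,

$$\mathbb P\big(B_T-\tfrac12\alpha_\varepsilon([0,T],[0,T])\ge aT^2\big)\le e^{-MT}.\tag{5.2}$$

Let $I,J$ be adjacent intervals of length $t\le T$. Expand in Fourier variables $\xi_1,\dots,\xi_m$, order the times, and put $\lambda_k=\xi_k+\dots+\xi_m$ and $\lambda_{m+1}=0$. The Cauchy–Schwarz inequality over permutations gives

$$\mathbb E(\alpha(I,J)-\alpha_\varepsilon(I,J))^m\le(m!)^2e^{2t}\int\prod_{k=1}^m\frac{1-e^{-\varepsilon|\lambda_k-\lambda_{k+1}|^2/2}}{(1+|\lambda_k|^2/2)^2}\,d\lambda\le(m!)^2e^{2t}(C\varepsilon^{1/4})^m.$$

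For the last inequality, bound each numerator by $\varepsilon^{1/4}(1+|\lambda_k|)^{1/2}(1+|\lambda_{k+1}|)^{1/2}$.

Bisect $[0,T]$ into $n=2^k$ pieces $I_i$. The difference in (5.2) is at most $\sum_iB(I_i)$ plus $n-1$ terms $\alpha(I,J)-\alpha_\varepsilon(I,J)$ as above. By independence and scaling, $\mathbb P(\sum_iB(I_i)\ge aT^2/2)\le C^ne^{-cnaT}$. Fix $n$ large. Then apply Chebyshev's inequality to the other terms, with an even $m\in[T,T+2]$ and $\varepsilon$ small. This proves (5.2).

*Step 2.* We use the following theorem of Mukherjee and Varadhan [15]. Let $\mathcal X$ consist of the at most countable collections $\{m_i\}$ of measures on $\mathbb R^2$, each taken modulo translations, with total mass at most one. Convergence in $\mathcal X$ means convergence of $\sum_i\int f\,dm_i^{\otimes k}$ for all $k\ge2$ and all continuous translation-invariant $f$ that vanish as $\max|x_j-x_l|\to\infty$. Then $\mathcal X$ is compact and metrizable, and $\{L_T\}$ satisfies a large deviation principle in $\mathcal X$ with speed $T$. The rate function is lower semicontinuous. It equals $\mathcal I=\frac12\sum\|\nabla w_i\|_2^2$ if $m_i=w_i^2\,dx$ with $0\le w_i\in H^1$, and is infinite otherwise.

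Suppose a sequence of probability measures converges to $\{\rho\}$ in $\mathcal X$. The test functions with $k=2$ show that suitable translates are tight, and every weak limit point is a translate of $\rho$. So there is an open neighborhood $O$ of $\{\rho\}$ such that $\{L_T\}\in O$ implies $\Omega_\delta$.

The functional $q_\varepsilon=\sum_i\iint p_\varepsilon(x-y)\,m_i(dx)m_i(dy)$ is continuous. On $\{\mathcal I<\infty\}$ put $q=\sum\|w_i\|_4^4$. By the Hölder and Sobolev inequalities,

$$0\le\langle w^2,w^2-p_\varepsilon*w^2\rangle\le C\sqrt\varepsilon\,\|w^2\|_3\|\nabla w^2\|_{3/2}\le C\sqrt\varepsilon\,\|w\|_{H^1}^4.$$

Thus $q_\varepsilon\le q$, and $q$ is continuous on the sublevel sets of $\mathcal I$.

If $\mathcal I\le\frac12$ and $q\ge1/\gamma$, then (1.3) gives

$$1\le\gamma q\le\sum_i\|w_i\|_2^2\|\nabla w_i\|_2^2\le1.$$

So there is a single component, and it is an extremal with $\|w\|_2=\|\nabla w\|_2=1$. It is therefore a translate of $\phi$.

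By compactness, there is $a>0$ such that $\mathcal I\ge\frac12+a$ on the closed set $\{q_\varepsilon\ge1/\gamma-2a\}\setminus O$, for every $\varepsilon$. Outside the event in (5.2), $\mathcal E_T\setminus\Omega_\delta$ forces $\{L_T\}$ into this set. The large deviation upper bound finishes the proof. □

Next we fix the position of the path. Let

$$\mathcal D_\delta=\{d(L_T,\rho)<\delta,\ Z_1^2+Z_2^2\le1\},\qquad v_T=\frac\pi{\gamma\|\partial_1\rho\|_2^2\,T}.$$

Let $\mathcal V$ be the area of the set of $y$ for which the path $X+y$ lies in $\mathcal D_\delta$.

LEMMA 5.2. *Given $\varepsilon>0$, for every small $\delta$ there is $\delta'>0$ such that, for large $T$,*

$$(1-\varepsilon)v_T1_{\Omega_{\delta'}}\le\mathcal V\le(1+\varepsilon)v_T.$$

PROOF. Since $\mathcal V$ is translation invariant, we may assume $d(L_T,\rho)<\delta$. Every admissible $y$ then lies in a disc $\{|y|\le r(\delta)\}$, where $\delta\le r(\delta)\to0$ as $\delta\to0$.

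Put $F_i(y)=\int e_i(x+y)L_T(dx)$ for $i=1,2$. The second condition in $\mathcal D_\delta$ reads $|F(y)|\le(\gamma T)^{-1/2}$. On the disc, the derivative of $F$ is $-\|\partial_1\rho\|_2\,\mathrm{Id}+o(1)$, uniformly as $\delta\to0$. So $F$ is injective there, and a change of variables gives the upper bound.

If $d(L_T,\rho)<\delta'<\delta/2$, then every $|y|<\delta/2$ satisfies the first condition in $\mathcal D_\delta$, and $|F(0)|\le C\delta'$. For small $\delta'$, the image of $\{|y|<\delta/2\}$ contains a fixed neighborhood of $0$. This gives the lower bound. □

PROOF OF THEOREM 1.1. For small $\delta$, paths in $\mathcal D_\delta$ visit the unit disc and satisfy $|S|\le C\delta T$. Under $\int\mathbb P^y\,dy$, the paths that visit the unit disc and have an endpoint outside $\{|x|\le T^2\}$ have mass $O(e^{-cT^3})$. So by (4.1), for any translation-invariant event $E$,

$$\mathbb E[1_E\mathcal V]=\int\mathbb P^y(E\cap\mathcal D_\delta)\,dy=e^{-T/2}\,\mathbb M[e^{-S};E\cap\mathcal D_\delta]+O(e^{-T}).\tag{5.3}$$

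We must therefore find the limit of $\sqrt T\,\mathbb M[e^{-S};\mathcal E_T\cap\mathcal D_\delta]$.

On $\mathcal E_T\cap\mathcal D_\delta\cap\{S<0\}$, (5.1) gives $R_3\ge(1-C\delta)|S|-1$. Split the range of $S$ into unit intervals. Use Proposition 4.3(a) for $S>0$ and Proposition 4.4(b) for $S<0$. For small $\delta$ and integers $k\ge1$, we obtain

$$\begin{aligned}\sqrt T\,\mathbb M[e^{-S};\mathcal E_T\cap\mathcal D_\delta,|S|>k]&\le Ce^{-k}+C\sum_{k\le j\le C\delta T}e^j\big(e^{-(1+\eta)(1-C\delta)j}+e^{-aT}\big)\\&\le Ce^{-\eta k/2}+Ce^{-aT/2}.\end{aligned}\tag{5.4}$$

Now fix $k$ and $\varepsilon\in(0,1)$, and consider $\{|S|\le k\}$. There $Z_0\to0$ uniformly. The condition $d(L_T,\rho)<\delta$ may be dropped, since its complement has mass $O(e^{-cT})$ by Lemma 4.1(b) applied to finitely many test functions. By Proposition 4.4(a), for all large $N$ the event $\{|R_N-\mu_N|\ge\varepsilon\}$ contributes at most $\varepsilon$ in the limit.

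Put $\omega_N(z)=\mu_N+\frac12\sum_{j=1}^{N-1}z_j^2$. By (5.1) and Proposition 4.3(b), the upper and lower limits of the contribution of $\{|S|\le k\}$ lie, up to an error $\varepsilon$, between the two numbers

$$\|\phi\|_1^2\int_{-k}^k\int_{z_1^2+z_2^2\le1}e^{-s}\,1\{s+\omega_N(z)\ge\pm2\varepsilon\}\,\mathfrak n_N(0,z)\,dz\,ds.\tag{5.5}$$

For $1\le p\le1+\eta$, let

$$\mathcal J_N(p)=\int_{z_1^2+z_2^2\le1}e^{p\omega_N(z)}\,\mathfrak n_N(0,z)\,dz.$$

Without the restriction $|s|\le k$, (5.5) would equal $\|\phi\|_1^2e^{\mp2\varepsilon}\mathcal J_N(1)$. The restriction changes it by at most $Ce^{-k}+Ce^{-\eta k}\mathcal J_N(1+\eta)$.

Weighting the law of $G_j$ by $e^{pG_j^2/2}$ multiplies its mass by $(1-p\sigma_j^2)^{-1/2}$ and its variance by $(1-p\sigma_j^2)^{-1}$. By Lemma 2.1,

$$\mathcal J_N(p)=\frac{e^{p\mu_N}}{\sqrt{2\pi s_N(p)}}\prod_{j=3}^{N-1}(1-p\sigma_j^2)^{-1/2}\int_{z_1^2+z_2^2\le1}e^{(p-1)(z_1^2+z_2^2)/2}\,\frac{dz_1dz_2}{2\pi},$$

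where

$$s_N(p)=\sum_{j=3}^{N-1}\frac{b_j^2\sigma_j^2}{1-p\sigma_j^2}+\sum_{j\ge N}b_j^2\sigma_j^2.$$

Since $\sigma_j^2=2\kappa_j+O(\kappa_j^2)$, the formula for $\mu_N$ shows that $\mathcal J_N(1+\eta)$ is bounded in $N$. By (2.6), $s_N(1)\to1$. Also $1-\sigma_j^2=(1-3\kappa_j)/(1-\kappa_j)$ and $\kappa_0+\kappa_1+\kappa_2=5/3$. Therefore

$$\mathcal J_N(1)\to\mathcal J:=\frac{2^\nu e^{-\nu\gamma_{\rm E}-5/3}D}{2\sqrt{2\pi}}.$$

Let $T\to\infty$, $N\to\infty$, $\varepsilon\to0$ and $k\to\infty$, in that order. We conclude that $\sqrt T\,\mathbb M[e^{-S};\mathcal E_T\cap\mathcal D_\delta]\to\|\phi\|_1^2\mathcal J$ for every small $\delta$. By (5.3), Lemma 5.2 and Proposition 5.1,

$$\mathbb P(\mathcal E_T)\sim\pi^{-1}\gamma\|\partial_1\rho\|_2^2\,\|\phi\|_1^2\,\mathcal J\sqrt T\,e^{-T/2}.\tag{5.6}$$

Finally, by (2.1) and scaling, $\mathbb P(\mathcal E_T)=\mathbb P(\beta_1\ge t)$ when $\gamma t=T/2-\nu(\log T-1)$. In that case $T\sim2\gamma t$ and $e^{-T/2}=e^{\nu}T^{-\nu}e^{-\gamma t}$. Substituting in (5.6), together with

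$$\gamma\|\partial_1\rho\|_2^2\,\|\phi\|_1^2=\|Q\|_1^2\,\|Q\nabla Q\|_2^2\big/\|Q\|_2^4,$$

proves the theorem. □

REMARK 5.3. For a translation-invariant event $E$, the same estimates bound $\mathbb P(E\mid\mathcal E_T)$ by $C(ke^k\mathbb M^*(E)+e^{-\eta k/2}+e^{-cT})$ for every $k$. Optimizing in $k$ gives

$$\mathbb P(E\mid\mathcal E_T)\le C\,\mathbb M^*(E)^c+Ce^{-cT}.\tag{5.7}$$

**6. The bridge and the density of states.** Let $\mathbb P_T^{x,x}$ be the law of the bridge from $x$ to $x$ of duration $T$, with time read modulo $T$. On any arc of length at most $2T/3$, its increments have density at most $3$ with respect to those of Brownian motion. Let $I_1,I_2,I_3$ be the thirds of $[0,T]$, and set $I_4=I_1$. Then $B_T$ is well defined for the bridge, and

$$B_T=\sum_{i=1}^3\big(B(I_i)+\alpha(I_i,I_{i+1})\big),\qquad U_N([0,T])=\sum_{i=1}^3\big(U_N(I_i\cup I_{i+1})-U_N(I_i)\big).\tag{6.1}$$

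PROOF OF THEOREM 1.3. First, Proposition 5.1 holds for $\mathbb P_T^{0,0}$. In Step 1, apply the Brownian estimates to the six terms of the first identity in (6.1). In Step 2, replace $L_T$ by $L_{T-1}$. This changes it by $O(1/T)$ in total variation, and the bridge on $[0,T-1]$ has density at most $T$ with respect to Brownian motion.

Next define

$$\mathbb L=(2\pi T)^{-1}\int e^{S+T/2}\,\mathbb P_T^{x,x}\,dx,\qquad\mathbb M^\circ=\chi(X_0)\,\mathbb L.$$

The measure $\mathbb L$ is invariant under rotations of time. Under it, $X_0$ has density $h_T(x,x)\le\rho(x)+Ce^{-cT}$. Splitting according to whether $|X_0|\ge T^2/2$, we get

$$\mathbb L(|X_0|\le T^2<|X_s|)\le Ce^{-cT}+CT^4e^{CT-cT^3}.$$

So a rotation of time changes $\mathbb M^\circ$ by $O(e^{-cT})$ in total variation.

Let $F$ depend on the path over $[0,s]$, where $1\le s\le T-1$. Write $h_{T-s}=\phi\otimes\phi+\bar h_{T-s}$ on the remaining arc. By (2.2),

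$$\big|\mathbb M^\circ[F]-\langle\chi\phi,\mathcal T_s[F]\phi\rangle\big|\le CT^4e^{-c(T-s)}\sup_x\|\mathcal T_s[F](x,\cdot)\|_2,\tag{6.2}$$

where $\mathcal T_s[F](x,y)$ denotes the kernel.

If $|F|\le1$, the supremum is at most $C$. Hence Lemma 4.1(a) holds for $\mathbb M^\circ$ whenever $F$ depends on an arc of length at most $2T/3$. For the exponential functionals of Lemma 4.1(b), take $s=T-T^{1/4}$; the supremum is then at most $C\max(1,e^{T\Lambda(f)})$. Hence Lemma 4.1(b) and (c) hold for $\mathbb M^\circ$, with $1$ in place of $\|\phi\|_1^2$.

In Section 4, Lemma 4.1(a) was used only twice. In Lemma 4.2 it was applied to $r_\theta$, which depends on an arc of length at most $T/2$. In Proposition 4.4(a) we now use the second identity in (6.1). Each of its terms depends on an arc of length at most $2T/3$ and omits a third. The Markov property within an omitted interval holds for $\mathbb M^\circ$ as well. So Propositions 4.3 and 4.4 hold for $\mathbb M^\circ$, again with $1$ in place of $\|\phi\|_1^2$.

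Formula (5.3) becomes

$$(2\pi T)^{-1}\mathbb E_T^{0,0}[1_E\mathcal V]=e^{-T/2}\,\mathbb M^\circ[e^{-S};E\cap\mathcal D_\delta]+O(e^{-T}).$$

The rest of Section 5 is unchanged, and it gives $\mathbb P_T^{0,0}(\mathcal E_T)\sim2\pi T\|\phi\|_1^{-2}\,\mathbb P(\mathcal E_T)$.

For the unit bridge, the expectation in (1.1) equals $\frac1{2\pi}\log\frac1\varepsilon+o(1)$. So under $\mathbb P_T^{0,0}$, the variable $B_T$ has the law of $T\beta_1^\circ+\frac1{2\pi}T\log T$. The first asymptotic formula now follows from Theorem 1.1.

By [14], Sections 3 and 4, for small $s>0$,

$$\int e^{-s\lambda}\,\mathcal N(d\lambda)=\frac1{2\pi s}\,\mathbb E_s^{0,0}e^{B_s}=\frac{s^{s/2\pi}}{2\pi s}\,\mathbb Ee^{s\beta_1^\circ}.$$

Let $\zeta$ be an independent spectrally negative $1$-stable variable with $\mathbb Ee^{s\zeta}=s^{s/2\pi}$ for $s>0$. By uniqueness of Laplace transforms, $\mathcal N$ has density

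$$\mathcal N'(\lambda)=\frac1{2\pi}\,\mathbb P(\beta_1^\circ+\zeta\ge-\lambda).$$

For $t\ge1$, the ratio $\mathbb P(\beta_1^\circ\ge t-x)/\mathbb P(\beta_1^\circ\ge t)$ is at most $C(1+|x|)^2e^{\gamma x}$, and it tends to $e^{\gamma x}$ as $t\to\infty$. Dominated convergence and $\mathbb Ee^{\gamma\zeta}=\gamma^\nu$ give the second formula. □

**7. The lim sup result.** Put $Y_t=\gamma\beta_t/t$ and $\Psi(u)=\mathbb P(Y_1\ge u)$. Write $\beta(I)=B(I)-\mathbb EB(I)$.

LEMMA 7.1. *For large $u$ and $0<r\le1$,*

$$\mathbb P\Big(\sup_{s\le1}\gamma\beta_s\ge u\Big)\le C\Psi(u),\qquad\mathbb P(Y_r\ge u,\,Y_1\ge u)\le C\Psi(u)e^{-cu(1-r)}.$$

PROOF. By (2.1), $\beta_1\ge\beta_s+\beta([s,1])-C$. The variable $\beta([s,1])$ is independent of the past and exceeds $-C$ with probability at least $\frac12$. Apply a first-passage decomposition over finite sets of times and use continuity. This bounds the first probability by $2\Psi(u-C)$, which is at most $C\Psi(u)$ by Theorem 1.1.

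For the second bound, choose $T$ with $u=T/2-\nu(\log T-1)$, so that $\{Y_T\ge u\}=\mathcal E_T$. Let $s=rT$ and $k=T-s$; we may assume $k\ge1$. By scaling, it suffices to show that $\mathbb P(Y_s\ge u\mid\mathcal E_T)\le Ce^{-ck}$. We use two facts.

- By (5.7), Proposition 4.3(a) and Lemma 4.1(a), we have $\mathbb P(E\mid\mathcal E_T)\le Ce^{-ck}$ whenever $E$ is translation invariant, omits an interval of length $T/5$, and satisfies $\widehat{\mathbb P}(E)\le Ce^{-ck}$.
- By Propositions 3.3(a) and 3.4, $\widehat{\mathbb P}(|U_1(I)|\ge x|I|)\le Ce^{-cx}$ whenever $|I|\ge1$.

Suppose $s\le4T/5$, and take $E=\{Y_s\ge u\}$. If $s\le1$, then $\widehat{\mathbb P}(E)\le C\Psi(u)^{1/2}$ by (2.3). If $s\ge1$, then

$$Y_s\le\ell_s(V)^2/2s+\gamma U_1([0,s])/s+\nu.$$

So $E$ forces either $\gamma U_1([0,s])\ge sT/50$ or $\ell_s(V)^2\ge0.9sT$. The latter implies $s\ge cT$ and $\ell_s(V)\ge s\sqrt{9/8}$. By the second fact and (2.5), $\widehat{\mathbb P}(E)\le Ce^{-cT}$.

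Now suppose $s>4T/5$. By Theorem 1.1, $\mathbb P(Y_T\ge u+k/8\mid\mathcal E_T)\le Ce^{-k/8}$. If $Y_s\ge u$ and $Y_T<u+k/8$, then

$$\gamma(B_T-B_s)\le ku+kT/8+\nu k\log T\le\tfrac23kT.$$

Let $J=[s,T]$. By (2.1), either $\gamma B(J)\le-kT/100$, or $\gamma\alpha(I,J)\le0.9k|I|$ for one of the two halves $I$ of $[0,s]$. Each of these three events is translation invariant and omits an interval of length $T/5$.

The first event has $\widehat{\mathbb P}$-probability at most $Ce^{-cT}$, because $B(J)\ge U_1(J)$. For the other two, write

$$\gamma\alpha(I,J)=\ell_I(V)\ell_J(V)+\gamma W_1(I,J).$$

Here $W_1(I,J)$ is a signed sum of at most four terms $U_1$ over intervals with lengths in $[1,T]$. The second fact and (2.5) give the bound $Ce^{-ck}$. □

PROOF OF THEOREM 1.4. By the standard truncation of Erdős [9], we may assume $\frac12\log\log t\le g(t)\le2\log\log t$ for large $t$. Let $t_n=\exp(n/\log n)$ and $u_n=g(t_n)$. Then $\log(t_{n+1}/t_n)\sim1/\log n$ and $u_n\asymp\log n$. By Theorem 1.1, the integral converges if and only if $\sum\Psi(u_n)<\infty$. Fix $M>0$.

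Suppose the sum converges. By Lemma 7.1 and scaling,

$$\mathbb P(Y_t\ge u_n-M\text{ for some }t\in[t_n,t_{n+1}])\le C\Psi\big((u_n-M)t_n/t_{n+1}\big)\le C\Psi(u_n).$$

The Borel–Cantelli lemma shows that the lim sup is at most $-M$.

Suppose the sum diverges. Let $A_n=\{Y_{t_n}\ge u_n+M\}$, so that $\sum\mathbb P(A_n)=\infty$. If $0<n-m\le(\log n)^3$, Lemma 7.1 gives

$$\mathbb P(A_m\cap A_n)\le C\,\mathbb P(A_m)\,e^{-c\min(n-m,\,\log m)}.$$

The sum over such $n$ is at most $C\mathbb P(A_m)$.

If $n-m>(\log n)^3$, then $t_m/t_n\le Cn^{-6}$. For $a<t$ we have

$$\beta_t-\beta([a,t])=\beta_a+\alpha([0,a],[a,t])-\mathbb E\alpha([0,a],[a,t]),\tag{7.1}$$

and the right-hand side has $L^1$ norm at most $C\sqrt{at}$. Since $\beta([t_m,t_n])$ is independent of $A_m$,

$$\mathbb P(A_m\cap A_n)\le\mathbb P(A_m)\Psi(u_n+M-1)+Cn^{-3}\le C\,\mathbb P(A_m)\mathbb P(A_n)+Cn^{-3}.$$

By the Kochen–Stone lemma [10], the lim sup is at least $M$ with positive probability.

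For fixed $a$, the variable $\alpha([0,a],[a,t])$ increases in $t$ and has mean $O(\log t)$. So (7.1) is $o(t)$ almost surely. Hence the lim sup is measurable with respect to the increments after time $a$, for every $a$, and is almost surely constant. Since $M$ is arbitrary, the test is proved.

For the last assertion, take $g(t)=\log\log t+b\log\log\log t$ for large $t$. The integral converges exactly when $b>\frac52-\nu$. □
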